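\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\sM}{\mathsf M}
\newcommand{\sN}{\mathsf N}
\newcommand{\sK}{\mathsf K}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Op}{Op}

\title[Isospectrality of connections and matrix potentials]{Isospectrality of connections and matrix potentials in negative curvature}
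\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A Laplace-type operator $\nabla^*\nabla+Q$ is specified by a vector bundle, a connection and a matrix potential. We determine what its spectrum remembers of these data, in every rank and dimension, on a closed negatively curved manifold with simple length spectrum. Two such operators on real bundles have the same eigenvalues, with finitely many exceptions, if and only if they are related by a Darboux transformation, that is, by a differential intertwiner which is invertible up to a polynomial in the operator. The proof assembles the wave invariants of all orders into a cocycle over the geodesic flow, then builds the intertwiner recursively by Liv\v sic theory and tensor tomography.

It follows that the spectrum determines a flat bundle together with an arbitrary matrix potential. We also obtain a converse to Sunada's theorem: on finite covers of such a manifold, all isospectral scalar potentials come from Sunada's construction, and isospectral sets are finite.
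\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Inverse problems for Laplace-type operators}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq2$ with negative sectional curvature. Consider a real Euclidean vector bundle $E\to M$, a metric connection $\nabla$ on $E$ and a smooth field $Q$ of symmetric endomorphisms of $E$. The operator
$$P=\nabla^*\nabla+Q$$
is said to be of \emph{Laplace type}. Its spectrum is a sequence $\nu_1(P)\leq\nu_2(P)\leq\dots\to\infty$. Two such operators are \emph{gauge equivalent} if a parallel isometry $E_1\to E_2$ conjugates $Q_1$ to $Q_2$. Hermitian bundles enter this setting by forgetting the complex structure.

The metric being fixed, the inverse problem is to describe all the triples $(E,\nabla,Q)$ with a given spectrum. We study it under the usual assumption that $g$ has \emph{simple length spectrum}: distinct unoriented closed geodesics, iterates included, have distinct lengths. This holds for generic metrics \cite{Ab}.

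For scalar operators $\Delta+q$, Guillemin and Kazhdan \cite{GK} proved that the spectrum determines $q$ on surfaces, and \cite{CS} gives the same result in all dimensions. Magnetic Schr\"odinger operators are treated by dos Santos Ferreira and Florentin \cite{DF}. Brooks \cite{Br} showed, with Sunada's method \cite{Su}, that uniqueness can fail on finite covers, where lengths have multiplicities.

For systems, the closest work is that of Ceki\'c and Lefeuvre \cite{CL1,CL2}. They prove that the spectrum of $\nabla^*\nabla$ determines the bundle and the connection under a low-rank assumption, and they leave the general case open. They use the principal wave invariants, which are the traces of the holonomies along closed geodesics. These traces do not see $Q$, and in general they do not determine $\nabla$ either, as Paternain's transparent connections show \cite{Pat}.

To go further we follow the scheme by which Florentin \cite{Fl} recovers boundary jets from the Steklov spectrum. There, one looks at the first order at which two isospectral operators differ. The wave trace formula and Liv\v sic theory turn the discrepancy into a transport equation, tomography removes it, and one passes to the next order. For systems this scheme meets two obstacles. First, each order provides one number per closed geodesic, while the discrepancy is a matrix. We overcome this by using all orders at once. Second, the transport equations can have non-trivial solutions. These add up to an operator of the following kind, familiar from the theory of ordinary differential operators (see for instance \cite{BHY}).

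\begin{definition}
The operators $P_1$ and $P_2$ are \emph{Darboux equivalent} if there are differential operators $D$ from $E_1$ to $E_2$ and $D'$ from $E_2$ to $E_1$, and a non-zero real polynomial $\varpi$, such that
$$P_2D=DP_1,\qquad P_1D'=D'P_2,\qquad D'D=\varpi(P_1),\qquad DD'=\varpi(P_2).$$
\end{definition}

For example, $D=D'=d+d^*$ is a Darboux equivalence between the Hodge Laplacians on even and on odd forms.

\subsection{Main results}

We write $S_P(t)=\Tr\big(\sin(t\sqrt P)/\sqrt P\big)$ for the wave trace. In the three theorems below, $(M,g)$ is closed, connected and negatively curved, with simple length spectrum.

\begin{theorem}\label{A}
Let $P_1,P_2$ be Laplace-type operators on real bundles of arbitrary ranks over $M$. The following are equivalent:
\begin{enumerate}
\item $S_{P_1}-S_{P_2}$ is smooth on $(0,\infty)$;
\item the spectra of $P_1$ and $P_2$, with multiplicities, agree after deleting finitely many eigenvalues from each;
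\item $P_1$ and $P_2$ are Darboux equivalent.
\end{enumerate}
\end{theorem}

No genericity or irreducibility is required of the operators. Darboux equivalence cannot be replaced by gauge equivalence, even when the spectra agree exactly (Remark \ref{example}). It does reduce to gauge equivalence when the connections have small curvature, and this extends the Guillemin--Kazhdan theorem to matrix potentials of any size.

\begin{theorem}\label{B}
There is $\varepsilon_0>0$, depending only on $(M,g)$, with the following property. If the curvatures of the connections on $E_1$ and $E_2$ have operator norm at most $\varepsilon_0$ everywhere, in particular if both are flat, then $P_1$ and $P_2$ are isospectral if and only if they are gauge equivalent.
\end{theorem}

A scalar potential on a finite cover of $M$ is a matrix potential on a flat bundle over $M$. This leads to a classification on manifolds of the kind considered by Brooks.

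\begin{theorem}\label{C}
Let $M_1,M_2$ be connected finite Riemannian covers of $M$, and let $q_i\in C^\infty(M_i,\R)$. The operators $\Delta+q_1$ and $\Delta+q_2$ are isospectral if and only if there exist
\begin{itemize}
\item a finite cover $M_0$ of $M$ and a function $q_0\in C^\infty(M_0,\R)$,
\item a finite normal cover $\widehat M\to M_0$ with group $G_0$,
\item subgroups $H_1,H_2\subset G_0$ with $\R[H_1\backslash G_0]\simeq\R[H_2\backslash G_0]$ as $G_0$-modules,
\end{itemize}
such that $(M_i,q_i)$ is isometric to $H_i\backslash\widehat M$ equipped with the lift of $q_0$. Moreover, on a cover of degree $d$, at most $d$ potentials share any given spectrum.
\end{theorem}

Pesce \cite{Pe} proved a converse to Sunada's theorem for the Laplacians of the covers of a generic metric. In Theorem \ref{C} the potentials are arbitrary, and the fact that they descend to a common base is part of the conclusion.

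\subsection{Plan of the paper}

Section \ref{S2} recalls the results we need on transport equations, attaches to $P$ a cocycle built from formal plane waves, and states a trace formula for it. Section \ref{S3} shows that the spectrum determines this cocycle. Section \ref{S4} contains the recursive construction of the intertwiner and the proofs of Theorems \ref{A} and \ref{B}. Section \ref{S5} proves Theorem \ref{C} and discusses examples and questions. The trace formula is proved in Appendix \ref{App}.

\subsection*{Notations}
We denote by $\varphi_t$ the geodesic flow on $SM$, by $X$ its generator, and by $W^s,W^u$ and $W^{cs},W^{cu}$ its strong and weak invariant manifolds. Bundles are complexified, and pulled back to $SM$ or to the universal cover $\widetilde M$, without change of notation. The space of classical pseudodifferential operators of order $k$ is $\Psi^k$. The frequency is $\lambda>0$, and
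$$\hbar=(2i\lambda)^{-1},\qquad \cR=\C[[\hbar]],\qquad \K=\C((\hbar)).$$
Estimates and H\"older continuity of formal series are always meant coefficient by coefficient. The constants and exponents may depend on the coefficient.

\section{Preliminaries}\label{S2}

\subsection{Liv\v sic regularity and tensor tomography}

Let $F\to M$ be a Hermitian bundle with a unitary connection. For the following regularity theorem see \cite{BL,CL1}; the scalar case is in \cite{LMM}.

\begin{theorem}\label{reg}
If $w$ is a H\"older section of $F$ over $SM$, differentiable along the flow, and $\nabla_Xw$ is smooth, then $w$ is smooth.
\end{theorem}

Let $\Omega_m$ be the space of smooth sections of $F$ over $SM$ which are spherical harmonics of degree $m$ in each fibre. It is identified with the space of trace-free symmetric $m$-tensors with values in $F$. One has $\nabla_X=X_++X_-$ with $X_\pm:\Omega_m\to\Omega_{m\pm1}$. The operator $X_+$ has injective principal symbol, so its kernel in each $\Omega_m$ is finite dimensional.

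\begin{theorem}[Guillarmou--Paternain--Salo--Uhlmann {\cite[Section 4]{GPSU}}]\label{tomo}
If $w$ is smooth and $\nabla_Xw$ has finite degree, then $w$ has finite degree. Moreover, $X_+$ is injective on $\Omega_m$ whenever $m\geq1$ and $m\geq C_g\|\mathrm{curv}\,F\|_\infty$, where $C_g$ depends only on $(M,g)$.
\end{theorem}

Hence there is an integer $N\geq0$ such that $X_+$ is injective on $\Omega_m$ for all $m>N$, and $N=0$ is allowed if the curvature of $F$ is small. By looking at the component of highest degree, we get for smooth $w$
\begin{equation}\label{deg}
\deg\nabla_Xw\leq N+1\quad\Longrightarrow\quad\deg w\leq N.
\end{equation}

\subsection{Plane waves}

Given $z=(x,v)\in SM$, lift its geodesic to a line $c(t)$ in $\widetilde M$. Let $B$ be the Busemann function of the point $c(-\infty)$, normalized by $B(c(t))=t$. Put $V=\nabla B$ and $U=\nabla^2B$. There is a constant $\kappa>0$ such that $U\geq\kappa$ on $V^\perp$. By the standard regularity of the unstable foliation, $B$ is smooth and each of its covariant derivatives at $x$ is a H\"older function of $z$.

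An \emph{amplitude} along $z$ is a series $a=\sum_{j\geq0}\hbar^ja_j$, where each $a_j$ is the Taylor series along $c$ of a section of $E$. We call $a$ \emph{tempered} if every covariant derivative of every $a_j$ at $c(t)$, multiplied by
$$\tau(t)=\exp\Big(\tfrac12\int_0^t\tr U(c(s))\,ds\Big),$$
is polynomially bounded as $t\to-\infty$.

For $A\in\Psi^k$ we write $A^B=e^{-i\lambda B}Ae^{i\lambda B}$. By stationary phase, $A^B$ is a series $\sum_j\lambda^{k-j}A_j$ of differential operators. Their coefficients are smooth functions of the jets of $B$, and $A_0$ is the principal symbol of $A$ evaluated at $dB$. So $A^B$ acts on amplitudes, up to a power of $\hbar$. This action is compatible with composition, vanishes for smoothing operators, and preserves temperedness. In particular,
$$-\hbar(P-\lambda^2)^B=\cT:=\cT_0-\hbar P,\qquad \cT_0=\nabla_V+\tfrac12\tr U.$$
A \emph{plane wave} is a tempered solution of $\cT a=0$.

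For any solution of $\cT a=0$, let $J_{j,m}(t)$ be $\tau(t)$ times the symmetrized derivative $\nabla^ma_j(c(t))$ restricted to $V^\perp$. Put $J_m=\sum_j\hbar^jJ_{j,m}$.

\begin{lemma}\label{pw}
\begin{enumerate}
\item For each $\sigma\in E_x[[\hbar]]$ there is a unique plane wave with $a(x)=\sigma$. Its derivatives at $x$ are $\cR$-linear in $\sigma$ and H\"older in $z$.
\item There is a H\"older section $\Gamma$ of $\End(E)[[\hbar]]$ over $SM$ such that all plane waves satisfy
\begin{equation}\label{coc}
\nabla_tJ_0=\hbar\,\Gamma(\varphi_tz)J_0 .
\end{equation}
\item For each solution $a$ of $\cT a=0$ there is a unique plane wave $a^\flat$ such that all the $J_{j,m}(a-a^\flat)$ decay exponentially as $t\to+\infty$. Each coefficient of $a^\flat(x)$ depends linearly on finitely many of the $J_{j,m}(0)$.
\item A tempered solution of $\cT_0b=0$ which vanishes at $x$ is zero.
\end{enumerate}
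\end{lemma}

\begin{proof}
Differentiate $\cT_0a_j=Pa_{j-1}$ in $m$ normal directions, and use the same equation to eliminate derivatives in the direction $V$. This gives a linear system
\begin{equation}\label{sys}
(\nabla_t+U_m)J_{j,m}=\sum C^{\,j-j'}_{m,m'}(\varphi_tz)\,J_{j',m'} .
\end{equation}
Here $U_m\geq m\kappa$ is the derivation induced by $U$ on $m$-tensors, with $U_0=0$, and the coefficients are H\"older on $SM$. The sum runs over the pairs with $j'=j$, $m'<m$ and those with $j'<j$, $m'\leq m+2(j-j')$. The system is thus triangular for the lexicographic order, and its initial data can be prescribed freely.

We look for an invariant graph $J_m=G_m(\varphi_tz)J_0$, where $G_m=\sum_j\hbar^jG_{j,m}$ and $G_0=\mathrm{Id}$. On such a graph, the equation for $m=0$ takes the form \eqref{coc}, and the coefficient of $\hbar^j$ in $\hbar\Gamma$ involves only the $G_{j',m'}$ with $j'<j$. For $m\geq1$, invariance is an equation
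$$(\nabla_X+U_m)G_{j,m}=\text{a polynomial in finitely many earlier }G_{j',m'}.$$
Since $U_m\geq\kappa$, it has a bounded solution, given by an exponentially convergent integral over the past orbit. This solution is H\"older because orbits separate at most exponentially. So the $G_{j,m}$ exist by induction. Solutions of \eqref{coc} grow polynomially, by Duhamel's formula, so solutions on the graph are tempered.

For an arbitrary solution, the differences $J_m-G_mJ_0$ with $m\geq1$ satisfy a homogeneous triangular system whose diagonal blocks are the $\nabla_t+U_m$, $m\geq 1$. By induction they decay exponentially as $t\to+\infty$, and they vanish if the solution is tempered. This proves (1) and (2), and the same argument modulo $\hbar$ proves (4). Finally, $J_0$ satisfies \eqref{coc} up to an exponentially decaying term. It is therefore exponentially asymptotic to a unique solution of \eqref{coc}, which gives (3).
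\end{proof}

We denote by $\cG_t(z)$ the solution operator of \eqref{coc} and call it the \emph{plane wave cocycle} of $P$. It is $\cR$-linear, it reduces modulo $\hbar$ to parallel transport, and its coefficient of $\hbar^j$ is $O(1+|t|^j)$. Its construction is akin to the isolation of the first band of resonances by Faure and Tsujii \cite{FT}.

\subsection{Spectral invariants for Laplace-type operators}

Let $\gamma$ be a primitive closed geodesic of length $\ell$ through $z$. Put $A_\gamma=\cG_\ell(z)$ and $\mu=\tau(\ell)^{-1}$. Note that $\mu$ depends only on the metric.

\begin{theorem}\label{trace}
Assume that the length spectrum is simple. Let $\chi\in C_c^\infty(0,\infty)$ be equal to $1$ near $m\ell$, with no other length in its support. Then, as $\lambda\to\infty$,
$$\int e^{i\lambda t}\chi(t)S_P(t)\,dt\sim-2\hbar\,\mu^me^{i\lambda m\ell}\,W_m,\qquad W_m\in\cR,$$
and, as $m\to\infty$,
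$$W_m=\Big(\ell+\frac1{im}\,\partial_\lambda\Big)\tr A_\gamma^m+O(e^{-\varepsilon m}).$$
\end{theorem}

The existence of the expansion goes back to Duistermaat and Guillemin \cite{DG}. For scalar operators, the second formula is in the spirit of the normal form results of \cite{Gu,Ze} and of the monodromy formula of \cite{SZ}. We prove the theorem in Appendix \ref{App}.

We shall twice use the following observation. If $A\in GL_r(\cR)$ is unitary modulo $\hbar$, each coefficient of $A^m$ is a finite sum $\sum p_\omega(m)\omega^m$, with $p_\omega$ polynomials and $|\omega|=1$. A sum of this form which tends to $0$ as $m\to+\infty$ vanishes for all $m\in\mathbb Z$.

\begin{cor}\label{char}
If $S_{P_1}-S_{P_2}$ is smooth on $(0,\infty)$, then the cocycles $\cG^1$ and $\cG^2$ have the same trace along every closed geodesic, and $E_1,E_2$ have the same rank.
\end{cor}

\begin{proof}
The series $W_m$ agree for the two operators. Since $\partial_\lambda=-2i\hbar^2\partial_\hbar$ raises the order in $\hbar$, an induction on this order shows that $\tr A_{\gamma,1}^m-\tr A_{\gamma,2}^m\to0$. By the observation, this difference vanishes for all $m\in\mathbb Z$.
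\end{proof}

\section{Recovery of the plane wave cocycle}\label{S3}

We now pass from traces to the cocycle itself. The first two lemmas adapt the method of Parry \cite{Par} and Ceki\'c--Lefeuvre \cite{CL1}. The new point is Proposition \ref{split}, which makes up for the fact that $\cG$ is not unitary.

Since $\Gamma$ is H\"older and $\cG$ grows polynomially, $\cG$ has stable holonomies (compare \cite{KS})
$$H^s_{z\to z'}=\lim_{t\to+\infty}\cG_t(z')^{-1}\,I_t\,\cG_t(z),\qquad z'\in W^s(z),$$
where $I_t$ is parallel transport along the short segment from $\varphi_tz$ to $\varphi_tz'$. The unstable holonomies $H^u$ are defined in the same way with $t\to-\infty$. Holonomies compose along leaves and are equivariant under $\cG$. Along a leafwise path of small length $\delta$, they differ from parallel transport by $O(\delta^\theta)$ for some $\theta>0$. It is clear from the formula that a H\"older section which intertwines two cocycles also intertwines their holonomies.

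Fix a periodic point $z_0=(x_0,v_0)$ of period $\ell$, and put $A=\cG_\ell(z_0)$. A \emph{loop} is a pair $(z,T)$ with $z\in W^u(z_0)$ and $\varphi_Tz\in W^s(z_0)$. We set
$$\rho(z,T)=H^s_{\varphi_Tz\to z_0}\,\cG_T(z)\,H^u_{z_0\to z}.$$
This defines a representation $\rho$ of the free monoid on the set of loops, acting on $E_{x_0}[[\hbar]]$. Note that $\rho(z_0,\ell)=A$.

\begin{lemma}\label{parry}
If $\cG^1$ and $\cG^2$ have the same traces along closed geodesics, then $\rho^1$ and $\rho^2$ have the same character.
\end{lemma}

\begin{proof}
Take loops $(z_i,T_i)$, $1\leq i\leq l$, with matrices $\rho_i$. The loop $(\varphi_{-k\ell}z_i,T_i+2k\ell)$ has matrix $A^k\rho_iA^k$, and its endpoints are at distance $O(e^{-\varepsilon k})$ from $z_0$. By the shadowing lemma, a closed geodesic follows the concatenation of these $l$ orbit segments within $O(e^{-\varepsilon k})$. By H\"older continuity and polynomial growth, the trace of $\cG$ along it is
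$$\tr\big(A^k\rho_lA^{2k}\rho_{l-1}\cdots A^{2k}\rho_1A^k\big)+O(e^{-\varepsilon'k}).$$
So the difference of the main terms for the two cocycles tends to $0$. By the observation preceding Corollary \ref{char}, it vanishes for $k=0$.
\end{proof}

\begin{lemma}\label{ext}
\begin{enumerate}
\item An $\cR$-linear map which intertwines $\rho^1$ and $\rho^2$ is the value at $z_0$ of a H\"older section $p$ of $\Hom(E_1,E_2)[[\hbar]]$ which intertwines $\cG^1$ and $\cG^2$. Such a section is determined by its value at $z_0$.
\item A $\rho$-invariant direct summand of $E_{x_0}[[\hbar]]$ is the fibre at $z_0$ of a $\cG$-invariant H\"older bundle of direct summands of $E[[\hbar]]$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases, transport the given object over $W^{cu}(z_0)$ by $H^u$ and $\cG$, and over $W^{cs}(z_0)$ by $H^s$ and $\cG$. This is consistent because the object is invariant under $A$. Invariance under $\rho$ says that the two extensions agree on the dense set $Z=W^{cu}(z_0)\cap W^{cs}(z_0)$.

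As $W^{cs}(z_0)$ is dense, a fixed compact part of it meets every local unstable manifold. So the value at any point of $Z$ is obtained from the value at $z_0$ by $\cR$-linear maps which are uniformly bounded, together with their inverses. By the local product structure, two points of $Z$ at a small distance $\delta$ are joined by an unstable arc, a stable arc and a flow arc, of lengths $O(\delta)$ and with endpoints in $Z$. Hence the object is uniformly H\"older on $Z$, and it extends to $SM$ by continuity. Uniqueness in (1) follows from the invariance under holonomies and the density of $W^{cu}(z_0)$.
\end{proof}

\begin{prop}\label{split}
The representation $\rho$ is semisimple over $\K$.
\end{prop}

\begin{proof}
An invariant $\K$-subspace meets $E_{x_0}[[\hbar]]$ in an invariant direct summand. Let $\cV$ be the bundle it defines by Lemma \ref{ext}. Its reduction modulo $\hbar$ is invariant under parallel transport along the flow. So the orthogonal projector $\pi$ onto this reduction is H\"older and satisfies $\nabla_X\pi=0$, and it is smooth by Theorem \ref{reg}.

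Call $\Pi\in\Psi^0$ \emph{admissible} if its principal symbol is $\pi$ and $\Pi=\Pi^*=\Pi^2$ modulo smoothing operators. Such operators exist, by functional calculus applied to a self-adjoint quantization of $\pi$. We construct admissible operators $\Pi_k$, $k\geq1$, with $\Pi_{k+1}-\Pi_k\in\Psi^{-k}$ and
\begin{equation}\label{ind}
(1-\Pi_k)^Ba=O(\hbar^k)\quad\text{for every plane wave $a$ with $a(x)\in\cV_z$}.
\end{equation}

We first check that \eqref{ind} implies $[P,\Pi_k]\in\Psi^{1-k}$. We have
\begin{equation}\label{comm}
\cT(1-\Pi_k)^Ba=\hbar\,[P,\Pi_k]^Ba .
\end{equation}
Suppose that the commutator has order $d>1-k$, with principal symbol $q$. Then \eqref{ind} and \eqref{comm} give $q\pi=0$. Self-adjointness gives $q^*=-q$, and idempotence gives $q=q\pi+\pi q$. So $q=0$, as claimed.

For $k=1$ any admissible operator works. Indeed, $(1-\pi)a_0$ is a tempered solution of $\cT_0b=0$ which vanishes at $x$, so it is zero by Lemma \ref{pw}(4).

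Given $\Pi_k$, write $(1-\Pi_k)^Ba=\hbar^kb_k+O(\hbar^{k+1})$. By $\cR$-linearity and Lemma \ref{pw}(1), we have $b_k(x)=w(z)a_0(x)$ for a H\"older section $w=w\pi$. Also $\pi w=0$, since $\Pi_k(1-\Pi_k)$ is smoothing. By \eqref{comm}, $\cT_0b_k=qa_0$, where $q$ is a constant multiple of the symbol of order $1-k$ of $[P,\Pi_k]$. Evaluating along the geodesic gives $\nabla_Xw=q\pi$, so $w$ is smooth by Theorem \ref{reg}. Then Lemma \ref{pw}(4), applied to $b_k-wa_0$, shows that $b_k=wa_0$ as Taylor series.

Put $\tilde w=(2i)^{-k}w$. Choose a skew-adjoint $Y\in\Psi^{-k}$ with principal symbol $\tilde w-\tilde w^*$, and set $\Pi_{k+1}=e^Y\Pi_ke^{-Y}$. The principal symbol of $\Pi_{k+1}-\Pi_k$ is $\tilde w+\tilde w^*$, and $\tilde w^*a_0=0$. So \eqref{ind} holds at order $k+1$.

The asymptotic limit $\Pi$ of the $\Pi_k$ commutes with $P$ modulo smoothing operators. Therefore $\Pi^B$ maps plane waves to plane waves, and it defines a H\"older idempotent section of $\End(E)[[\hbar]]$ commuting with $\cG$. This idempotent is the identity on $\cV$ and equals $\pi$ modulo $\hbar$, so its image is $\cV$. Its value at $z_0$ commutes with $\rho$, and its kernel there is an invariant complement.
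\end{proof}

\begin{theorem}\label{iso}
If $S_{P_1}-S_{P_2}$ is smooth on $(0,\infty)$, there is a H\"older section $p$ of $\Hom(E_1,E_2)[[\hbar]]$ which intertwines $\cG^1$ and $\cG^2$ and such that $p(z_0)$ is invertible over $\K$.
\end{theorem}

\begin{proof}
By Corollary \ref{char}, Lemma \ref{parry} and Proposition \ref{split}, $\rho^1$ and $\rho^2$ are finite-dimensional semisimple representations with the same character, over a field of characteristic zero. They are therefore isomorphic \cite[\S20]{Bo}. Multiply an isomorphism by a power of $\hbar$ and apply Lemma \ref{ext}.
\end{proof}

\section{Determination of the operator}\label{S4}

In this section $\Omega_m$ and $N$ refer to the bundle $F=\Hom(E_1,E_2)$. We identify $w\in\Omega_m$ with the differential operator $w\cdot\nabla^m$, and put $\cD_k=\bigoplus_{m\leq k}\Omega_m$.

Decomposing principal symbols into spherical harmonics, we see that every differential operator of order at most $d$ from $E_1$ to $E_2$ can be written uniquely as $\sum_kD^{(k)}P_1^k$ with $D^{(k)}\in\cD_{d-2k}$. We identify it with the polynomial $\sum_kD^{(k)}\zeta^k$. The map $D\mapsto P_2D-DP_1$ then becomes a $\C[\zeta]$-linear map $L(\zeta)$ with real coefficients, which sends $\cD_k$ into $\cD_{k+1}[\zeta]$.

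For $w\in\Omega_m$, the operator $L(\zeta)w$ has order at most $m+1$, and its top order part is given by the symmetrization of $-2\nabla w$. Hence, if $D$ has components $w_m\in\Omega_m$,
\begin{equation}\label{tri}
\big(L(\zeta)D\big)_{m+1}=-2X_+w_m+\sum_{m'>m}L_{m,m'}(\zeta)\,w_{m'},
\end{equation}
where the $L_{m,m'}$ are linear operators depending polynomially on $\zeta$.

We embed $\R(\zeta)$ into $\K$ by $\zeta=\lambda^2$. For $w=\sum_mw_m\in\cD_k$ we put $\Op(w)=\sum_m(2\hbar)^mw_m\cdot\nabla^m$, so that
\begin{equation}\label{op}
\Op(w)^Ba=w\,a_0+O(\hbar).
\end{equation}
Every element of $\cD_k((\hbar))$ is uniquely a Laurent series $\sum_j\hbar^j\Op(w^{(j)})$ with $w^{(j)}\in\cD_k$.

If $D\in\cD_N((\hbar))$ and $a$ is a plane wave of $P_1$, then
\begin{equation}\label{def}
\cT^{2}D^Ba=-\hbar\,\big(L(\lambda^2)D\big)^Ba,
\end{equation}
where $\cT^2$ is the transport operator of $P_2$. So a solution of $L(\lambda^2)D=0$ maps plane waves to plane waves, up to a power of $\hbar$. It defines a H\"older section $p_D$ of $\Hom(E_1,E_2)((\hbar))$ which intertwines the cocycles. By \eqref{op} and Lemma \ref{ext}(1), the map $D\mapsto p_D(z_0)$ is injective.

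The next proposition is the recursive step. It shows that all intertwiners of the cocycles arise in this way.

\begin{prop}\label{rec}
Let $p$ be a H\"older section of $\Hom(E_1,E_2)[[\hbar]]$ which intertwines $\cG^1$ and $\cG^2$. Then $p=p_D$ for some $D\in\cD_N((\hbar))$ with $L(\lambda^2)D=0$.
\end{prop}

\begin{proof}
If $a$ is a plane wave of $P_1$, let $pa$ be the plane wave of $P_2$ with value $p(z)a(x)$ at $x$. Since $p$ intertwines the cocycles, $pa$ does not depend on the base point chosen on the geodesic. We construct $D_k=\sum_{j<k}\hbar^j\Op(w^{(j)})$, with $w^{(j)}\in\cD_N$, such that
$$b:=pa-D_k^Ba=O(\hbar^k)\quad\text{for all plane waves $a$}.$$
We start with $D_0=0$.

Given $D_k$, write $b=\hbar^kb_k+O(\hbar^{k+1})$. By $\cR$-linearity, $b_k(x)=w(z)a_0(x)$ for a H\"older section $w$ of $F$. By \eqref{def},
$$\big(\hbar L(\lambda^2)D_k\big)^Ba=\cT^2b=O(\hbar^k).$$
The operator $\hbar L(\lambda^2)D_k$ belongs to $\cD_{N+1}((\hbar))$. As $z$ and $a_0(x)$ are arbitrary, \eqref{op} shows that its expansion begins with $\hbar^k\Op(q)$ for some $q\in\cD_{N+1}$, possibly zero. Therefore $\cT_0^2b_k=qa_0$. Evaluating along the geodesic, we obtain
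$$\nabla_Xw=q .$$
By Theorem \ref{reg} the section $w$ is smooth, and by \eqref{deg} it belongs to $\cD_N$. Lemma \ref{pw}(4), applied to $b_k-wa_0$, gives $b_k=wa_0$. So we can take $w^{(k)}=w$.

The limit $D$ satisfies $D^Ba=pa$ for all plane waves. By \eqref{def} and \eqref{op}, $L(\lambda^2)D=0$.
\end{proof}

It remains to replace this formal series by an actual operator. Let $\mathcal H_{12}$ be the space of real differential operators $D$ such that $P_2D=DP_1$, tensored over $\R[\zeta]$ with $\R(\zeta)$. Define $\mathcal H_{21}$, $\mathcal H_{11}$ and $\mathcal H_{22}$ in the same way.

\begin{lemma}\label{fin}
The space $\mathcal H_{12}$ is finite dimensional over $\R(\zeta)$, and the solutions of $L(\lambda^2)D=0$ in $\cD_N((\hbar))$ form the space $\mathcal H_{12}\otimes_{\R(\zeta)}\K$.
\end{lemma}

\begin{proof}
Consider a solution which is either a polynomial in $\zeta$, of any order, or an element of $\cD_N((\hbar))$. By \eqref{tri}, its highest non-zero component is annihilated by $X_+$. So $w_m=0$ for $m>N$, and all the coefficients of $w_N$ lie in $\mathcal W_N:=\ker X_+|_{\Omega_N}$.

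Suppose that the coefficients of $w_{m'}$ lie in a fixed finite-dimensional space $\mathcal W_{m'}$ for each $m'>m$. Then \eqref{tri} shows that $X_+$ sends the coefficients of $w_m$ into a fixed finite-dimensional space. Since $X_+$ has a finite-dimensional kernel, they lie in a fixed finite-dimensional space $\mathcal W_m$. All these spaces can be taken invariant under complex conjugation.

On $\bigoplus_m\mathcal W_m$, the equation $L(\zeta)D=0$ is a finite linear system with coefficients in $\R[\zeta]$. Its space of solutions commutes with extension of the ground field.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
If (3) holds, $D$ is an isomorphism between the eigenspaces of $P_1$ and $P_2$ for every eigenvalue which is not a root of $\varpi$. This gives (2). Clearly (2) implies (1).

Assume (1). By Theorem \ref{iso}, Proposition \ref{rec} and Lemma \ref{fin}, the polynomial function $D\mapsto\det p_D(z_0)$ does not vanish identically on $\mathcal H_{12}\otimes\K$. As the field $\R(\zeta)$ is infinite, there is $D\in\mathcal H_{12}$ for which $p_D(z_0)$ is invertible. In the same way, there is $D_*\in\mathcal H_{21}$ for which $p_{D_*}(z_0)$ is invertible.

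Composition of operators makes $\mathcal H_{11}$ a finite-dimensional algebra over $\R(\zeta)$, and evaluation at $z_0$ is an injective homomorphism of this algebra. So $D_*D$ is not a zero divisor in $\mathcal H_{11}$, and it is therefore invertible. Put $D'=(D_*D)^{-1}D_*$. Then $D'D=1$. Evaluating at $z_0$, we also get $DD'=1$ in $\mathcal H_{22}$. Clearing the denominators in $\zeta$ gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
For $\varepsilon_0$ small, Theorem \ref{tomo} allows $N=0$ for $F=\Hom(E_1,E_2)$. If $w\in\Omega_0$, the equation $L(\zeta)w=0$ does not involve $\zeta$, and it is equivalent to
$$\nabla w=0,\qquad Q_2w=wQ_1 .$$
So $\mathcal H_{12}$ is spanned by the real solutions of these two equations. If $P_1$ and $P_2$ are isospectral, the determinant does not vanish identically on $\mathcal H_{12}$, as we have just seen. Hence some real solution $w$ is invertible at $x_0$, and then everywhere. The section $w(w^*w)^{-1/2}$ is a gauge equivalence. The converse is obvious.
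\end{proof}

\section{Further results and remarks}\label{S5}

We begin with the application to covers.

\begin{proof}[Proof of Theorem \ref{C}]
The condition is sufficient by Sunada's argument \cite{Su,Br}. Conversely, assume that the two operators are isospectral. Choose a connected finite normal cover $\widehat M\to M$, with group $G$, such that $M_i=H_i\backslash\widehat M$ for $i=1,2$. Let $\hat q_i$ be the lift of $q_i$ to $\widehat M$.

By direct image, $\Delta+q_i$ is a Laplace-type operator on a flat bundle $E_i$ over $M$. The lift of $E_i$ to $\widehat M$ is the trivial bundle with fibre $\R[H_i\backslash G]$. There the potential is diagonal, with entry $\hat q_i\circ g$ at the coset $H_ig$.

By Theorem \ref{B}, a constant $G$-equivariant isometry $T:\R[H_1\backslash G]\to\R[H_2\backslash G]$ conjugates these diagonal matrices at every point of $\widehat M$. Comparing joint eigenspaces, we find that for every function $\phi$ on $\widehat M$,
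$$T\big(\mathrm{span}\{H_1g:\ \hat q_1\circ g=\phi\}\big)=\mathrm{span}\{H_2g:\ \hat q_2\circ g=\phi\}.$$
Taking $\phi=\hat q_2$ shows that $\hat q_2=\hat q_1\circ g$ for some coset $H_1g$. This gives the bound on the number of isospectral potentials.

After replacing $H_1$ by a conjugate, we may assume that $\hat q_1=\hat q_2=:\hat q$. Let $G_0\subset G$ be the stabilizer of $\hat q$, which contains $H_1$ and $H_2$. For $\phi=\hat q$ the two spans are $\R[H_1\backslash G_0]$ and $\R[H_2\backslash G_0]$, and $T$ is a $G_0$-isomorphism between them. Finally, $\hat q$ descends to $M_0=G_0\backslash\widehat M$.
\end{proof}

Theorem \ref{A} also shows that two spectra cannot be asymptotic to all orders without being eventually equal.

\begin{cor}
Under the assumptions of Theorem \ref{A}, if $\nu_k(P_1)-\nu_k(P_2)=O(k^{-\infty})$, then $\nu_k(P_1)=\nu_k(P_2)$ for all large $k$.
\end{cor}

\begin{proof}
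The difference of the wave traces is smooth. So there is an integer $k_0$ such that $\nu_k(P_1)=\nu_{k+k_0}(P_2)$ for large $k$. Then $\nu_{k+k_0}(P_2)-\nu_k(P_2)=O(k^{-\infty})$. If $k_0\neq0$, the spectrum of $P_2$ would be bounded, which is absurd.
\end{proof}

\begin{remark}\label{example}
Take a closed oriented hyperbolic $4$-manifold, and a nearby metric with simple length spectrum. Let $P_\pm$ be the Hodge Laplacians on the bundles $\Lambda^\pm$ of self-dual and anti-self-dual $2$-forms. The operators $D=d^-d^*$ and $D'=d^+d^*$ form a Darboux equivalence, with $\varpi(\zeta)=\zeta^2/4$. The signature is zero, so $P_+$ and $P_-$ are exactly isospectral. However, the Pontryagin numbers of $\Lambda^\pm$ are $\pm2\chi(M)\neq0$, so these bundles are not even isomorphic. The same pair of bundles is used in \cite{CL1} for the holonomy problem.
\end{remark}

Theorem \ref{A} reduces the inverse spectral problem to a question about differential operators, but it does not list the Darboux equivalent pairs when the connections have large curvature. For instance, we do not know whether there are non-trivial pairs with $Q_1=Q_2=0$ on a surface with simple length spectrum. We do not know either whether Theorem \ref{A} holds for all Anosov metrics with simple length spectrum, since Theorem \ref{tomo} requires negative curvature.

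\appendix
\section{Proof of the trace formula}\label{App}

We prove Theorem \ref{trace}. Let $c$ be a lift of the closed geodesic, and write $\gamma$ also for the deck transformation which translates $c$ by $\ell$. Near $c$ we use coordinates $(t,y)$, where $t=B$, the coordinate $y\in\R^{n-1}$ is constant along the gradient lines of $B$, and $c=\{y=0\}$. Then
$$\gamma(t,y)=(t+\ell,f(y)).$$
The gradient lines diverge exponentially, so $f$ is a contraction. All the derivatives of $f^m$ at $0$ are $O(e^{-\varepsilon m})$.

Let $\cS$ be the $\cR$-module of solutions of $\cT a=0$ along $c$, and let $\mathcal P\subset\cS$ be the submodule of plane waves. Restriction $r_t$ to the level $t$ identifies $\cS$ with a module of formal power series in $(y,\hbar)$. The operator $\sM=\mu^{-1}\gamma^*$ acts on amplitudes and commutes with $\cT$. On $\cS$ it commutes with $a\mapsto a^\flat$, and on $\mathcal P$ it is represented by $A_\gamma$.

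If $b$ is an amplitude with compact support in $t$, solve $\cT a=b$ with $a=0$ for $t\ll0$. For large $t$ the solution agrees with an element of $\cS$, which we denote by $\sK b$. Solving the transport equations and integrating by parts in $t$, we find
$$\sK b=\int\sN_t\big(b(t,\cdot)\big)\,dt,$$
where the coefficient of $\hbar^j$ in $r_{t'}\sN_t$ is a differential operator in $y$ of order at most $2j$.

Finally, fix a smooth function $\theta(t)$ equal to $0$ for $t\ll0$ and to $1$ for $t\gg0$. Put $\vartheta=\theta-\theta(\cdot-\ell)$, so that $\sum_k\vartheta(\cdot+k\ell)=1$. Define $\sN:\cS\to\cS$ by $\sN a=\sK(\vartheta a)$.

\medskip\noindent\emph{Step 1: reduction to the axis.}
By the Hadamard construction on $\widetilde M$ \cite{Be,BGP}, the singularity of the kernel of $\sin(s\sqrt P)/\sqrt P$ at time $s=d(x,x')>0$ has a Fourier transform of the form
$$\mathsf G(x,x')\sim\lambda^{(n-3)/2}e^{i\lambda d(x,x')}\sum_j\lambda^{-j}u_j(x,x').$$
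The wave kernel of $M$ is the sum over the deck group, and we arrange this sum by conjugacy classes. The displacement function of a deck transformation is critical only on its axis. Since the length spectrum is simple, only the classes of $\gamma^m$ and $\gamma^{-m}$ contribute. Their contributions are equal because the kernel is real and symmetric. Thus
\begin{equation}\label{unf}
\int e^{i\lambda s}\chi(s)S_P(s)\,ds\sim2\int\vartheta(t)\,\tr\mathsf G(\gamma^mx,x)\,dx,
\end{equation}
where the integral is taken near $c$ and the fibres are identified by $\gamma^m$.

\medskip\noindent\emph{Step 2: a flat trace.}
Consider the forward solution of the wave equation with source $\delta(s-t)\,b(t,y)$. By geometric optics it is a progressing wave whose amplitudes solve the transport equations. Since $(P-\lambda^2)^B=-\hbar^{-1}\cT$, this means that, beyond the support of $b$,
\begin{equation}\label{go}
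\int\mathsf G(x,x')\,e^{i\lambda t'}b(x')\,dx'\sim-\hbar\,e^{i\lambda t}(\sK b)(x).
\end{equation}

For $t>t'$, the phase $\psi=d(x,x')-t+t'$ is non-negative and vanishes exactly when $y=y'$. Its Hessian in $y'$ is positive definite there. By the Morse lemma with parameters, $\psi=|\omega|^2/2$, where $\omega(t,y,t',y')\in\R^{n-1}$ is a defining function of $\{y=y'\}$. The stationary phase formula reads
$$\Big(\frac{\lambda}{2\pi i}\Big)^{(n-1)/2}e^{i\lambda|\omega|^2/2}\sim\sum_j\frac1{j!}\Big(\frac{i}{2\lambda}\sum_k\partial_{\omega_k}^2\Big)^j\delta(\omega).$$
It expands $e^{i\lambda(t'-t)}\mathsf G$ as a series of derivatives of $\delta(y-y')$. By \eqref{go}, this series is the kernel of $-\hbar\,r_t\sN_{t'}$.

The same formula applies on the submanifold $\{y=f^m(y')\}$, on which $\omega$ is a coordinate because $1-df^m(0)$ is invertible. So the expansion of \eqref{unf} can be computed term by term. We obtain the first formula of the theorem, with
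$$W_m=\int\vartheta(t)\,\Tr^\flat\big(r_t\sM^m\sN_t\big)\,dt .$$
Here $\Tr^\flat$ is the flat trace of Atiyah and Bott \cite{AB}, that is, the integral of the distribution kernel over the diagonal near $y=0$.

\medskip\noindent\emph{Step 3: large iterates.}
The coefficient of $\hbar^j$ in $r_t\sM^m\sN_t$ has the form
$$b\longmapsto\sum_{|\alpha|\leq2j}c_{\alpha,m}(y)\,(\partial^\alpha b)(f^m(y)),$$
and each Taylor coefficient of $c_{\alpha,m}$ at $0$ is polynomially bounded in $m$. Indeed, modulo $\hbar$ the operator $\sM$ is $b\mapsto e(y)\,b(f(y))$ with $e(0)$ unitary, so its powers have weights with bounded Taylor coefficients. The coefficient of $\hbar^j$ is a sum of $O(m^j)$ products of such powers with a bounded number of fixed operators.

Replacing $f^m$ by $0$ changes the flat trace, and each matrix entry in the basis of monomials, by $O(e^{-\varepsilon m})$. After this replacement the flat trace is $\sum_\alpha\tr\partial^\alpha c_{\alpha,m}(0)$. This is the sum of the diagonal entries over the monomials of degree at most $d$, for any fixed $d\geq2j$.

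By Lemma \ref{pw}(3), we can replace $\sM^ma$ by $\sM^ma^\flat$ in these finitely many entries, again with an error $O(e^{-\varepsilon m})$. The resulting operator factors through $\mathcal P$, and each of its coefficients depends on a finite jet of its argument. So its trace can be computed on $\mathcal P$. All of this is uniform for $t\in\operatorname{supp}\vartheta$. Integrating in $t$ gives
\begin{equation}\label{Wm}
W_m=\tr\big(A_\gamma^m\,\sN^\flat\big)+O(e^{-\varepsilon m}),
\end{equation}
where $\sN^\flat:\mathcal P\to\mathcal P$ is the map $a\mapsto(\sN a)^\flat$.

\medskip\noindent\emph{Step 4: the derivative in $\lambda$.}
For $a\in\cS$, let $\mathsf Ra$ be the sum of the solution of $\cT b=\theta a$ which vanishes for $t\ll0$ and the solution of $\cT b=(1-\theta)a$ which vanishes for $t\gg0$. Thus $\cT\mathsf Ra=a$. The operator $\sM^{-1}\mathsf R\sM$ is given by the same rule with $\theta(\cdot-\ell)$ in place of $\theta$. Hence
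$$\mathsf R-\sM^{-1}\mathsf R\sM=\sN .$$

Differentiating $(P-\lambda^2)(e^{i\lambda t}a)=0$ in $\lambda$ gives $\cT(it+\partial_\lambda)a=ia$. So the operator
$$\mathsf D=it+\partial_\lambda-i\mathsf R$$
maps $\cS$ to itself, and it satisfies the Leibniz rule for $\partial_\lambda$. Since $[t,\sM]=-\ell\sM$, we get
$$[\mathsf D,\sM]=-i\ell\,\sM+i\,\sM\sN .$$

In a basis of $\mathcal P$, the map $a\mapsto(\mathsf Da)^\flat$ has the form $\partial_\lambda+C$ for a matrix $C$ over $\cR$. Projecting the last identity onto $\mathcal P$ therefore gives
$$i\,A_\gamma\sN^\flat=i\ell A_\gamma+\partial_\lambda A_\gamma+[C,A_\gamma].$$
Multiply by $A_\gamma^{m-1}$ and take the trace. The commutator drops out, and
$$\tr\big(A_\gamma^m\,\sN^\flat\big)=\Big(\ell+\frac1{im}\,\partial_\lambda\Big)\tr A_\gamma^m .$$
Together with \eqref{Wm}, this proves Theorem \ref{trace}. \qed

\end{document}
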